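\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[leqno]{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\rest}{\restriction}
\newcommand{\lam}{\lambda}
\newcommand{\cat}{{}^\frown}
\newcommand{\bd}{\mathfrak b}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}

\title[Scales and the Lindel\"of property]{On two problems of
Arhangel'ski\u\i\ and Mi\v s\v cenko: Scales and the Lindel\"of property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 54D20, 03E04; Secondary: 54D15, 54G20, 54A35}
\keywords{discretely Lindel\"of space, linearly Lindel\"of space, normal
space, singular cardinal, smooth pcf scale}

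\begin{document}

\begin{abstract}
A space is \emph{discretely Lindel\"of} if each of its discrete subspaces
has Lindel\"of closure, and \emph{linearly Lindel\"of} if each of its
increasing open covers has a countable subcover.

Arhangel'ski\u\i\ asked whether regular discretely Lindel\"of spaces are
Lindel\"of. An older question, which goes back to Mi\v s\v cenko, asks the
same about normal linearly Lindel\"of spaces.

We use a pcf scale to arrange a space as an increasing union of closed
Lindel\"of subspaces in such a way that every discrete set lies in one of
them. This gives a counterexample to the first question in ZFC. A good
scale gives a single counterexample to both. Good scales exist in $L$, and
large cardinals are needed to get rid of them.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
All spaces are regular and Hausdorff. A space is \emph{discretely
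Lindel\"of} if the closure of every discrete subspace is Lindel\"of. It is
\emph{linearly Lindel\"of} if every open cover which is linearly ordered by
inclusion has a countable subcover; equivalently, if every subset of
uncountable regular cardinality has a complete accumulation point.
Lindel\"of spaces are discretely Lindel\"of, and discretely Lindel\"of
spaces are linearly Lindel\"of.

V.~Tkachuk \cite{Tk} proved that a space is compact as soon as all its
discrete subspaces have compact closures. A.~V.~Arhangel'ski\u\i\ \cite{A}
asked if the Lindel\"of property behaves in the same way: \emph{is every
discretely Lindel\"of space Lindel\"of?} (In \cite{A,AB} these spaces are
called strongly discretely Lindel\"of.) The answer is positive for
Tychonoff spaces of countable tightness \cite{AB} and for monotonically
normal spaces \cite{JTW}. See \cite{ATW} for other properties that are
reflected by closures of discrete sets.

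A linearly Lindel\"of space which is not Lindel\"of was found by
A.~Mi\v s\v cenko \cite{Mi} in 1962. Later K.~Kunen \cite{Ku} found a
locally compact one, and M.~Kojman and V.~Lubitch \cite{KL} obtained
examples with strong convergence properties from good scales. The question
\emph{is every normal linearly Lindel\"of space Lindel\"of?} goes back to
Mi\v s\v cenko and to N.~Howes \cite{H}, and is on M.~E.~Rudin's list
\cite{R2}. A counterexample has to be a Dowker space.

As far as we know, no counterexample to either question has been given,
even under additional axioms. We answer the first question negatively in
ZFC. The second is answered negatively under a weak pcf hypothesis, which
we have not been able to remove.

\subsection{Notation}
Throughout, $\mu$ is a singular cardinal of cofinality $\omega$ and
$\lam=\mu^+$. For ordinal functions on $\omega$, the relations $u<g$ and
$u\le g$ are meant at every coordinate, while $<^*$, $\le^*$ and $=^*$
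allow finitely many exceptions. We put $(u,g]=\{h: u<h\le g\}$.

A \emph{scale} at $\mu$ consists of a strictly increasing sequence
$\langle\mu_k:k<\omega\rangle$ of uncountable regular cardinals with limit
$\mu$, together with a $<^*$-increasing and cofinal sequence
$\overline f=\langle f_\xi:\xi<\lam\rangle$ in $\prod_k\mu_k$. For a limit
ordinal $\delta$, a function $h$ is an \emph{exact upper bound} of
$\overline f\rest\delta$ if $f_\xi<^*h$ for all $\xi<\delta$, and every
$u<^*h$ satisfies $u<^*f_\xi$ for some $\xi<\delta$.

As in \cite{KKS}, a scale is \emph{smooth} if $f_\delta$ is an exact upper
bound of $\overline f\rest\delta$ whenever $\cf\delta>\omega$. We call a
smooth scale \emph{good} if, in addition, each such $\delta$ has
$\cf f_\delta(k)>\omega$ for all but finitely many $k$. Also as in
\cite{KKS}, $\bd_\mu$ is the supremum of the bounding numbers of the
products $(\prod_k\nu_k,\le^*)$, where $\langle\nu_k:k<\omega\rangle$
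ranges over the increasing sequences of regular cardinals with limit $\mu$.

\subsection{The results}
We prove, for every singular $\mu$ of countable cofinality:

\medskip
\begin{enumerate}
\item[(1)] There is a zero-dimensional discretely Lindel\"of space whose
Lindel\"of number is $\mu$.
\item[(2)] If there is a good scale at $\mu$, then there is such a space
which is, moreover, normal.
\end{enumerate}
\medskip

In particular:

\medskip
\begin{enumerate}
\item[(a)] In ZFC, there is a discretely Lindel\"of space which is not
Lindel\"of.
\item[(b)] If $\square^*_\mu$ holds or $\bd_\mu>\mu^+$, for at least one
singular $\mu$ of countable cofinality, then there is a normal linearly
Lindel\"of space which is not Lindel\"of.
\end{enumerate}
\medskip

The method has a parallel in the work of Kojman, Kubi\'s and Shelah \cite{KKS} on
maximal almost disjoint families. There a scale turns a singular cardinal
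into a long, almost increasing union. An arbitrary large set is examined at
the first level which meets it in a large set, and smoothness disposes of
the levels of large cofinality. We use a scale to turn a space into an
increasing union of $\mu^+$ \emph{closed} levels. A discrete set then lies
inside a single level, and the main task is to prove that the levels are
Lindel\"of.

Some ingredients are borrowed. The open cover without a
countable subcover is Mi\v s\v cenko's. Refining a product topology by
cones over the members of a scale is an idea of S.~Todor\v cevi\'c
\cite{To}, and Lemma~\ref{unbounded} is a version of his argument. The
space in (2) has as its points those of the Kojman--Shelah subspace
\cite{KS} of Rudin's Dowker space \cite{R1}. The behaviour of small subsets
of that subspace under a good scale was studied in \cite{KL}, and
Lemma~\ref{closures} follows Rudin's proof of normality. The box topology,
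which is used in \cite{R1,KS}, makes the levels open and so is not linearly
Lindel\"of. Our neighbourhoods may be bounded from below at all
coordinates, but from above only at finitely many.

\subsection{Preliminary facts}
A point $\delta<\lam$ of uncountable cofinality is \emph{flat} in
$\overline f$ if there is a $<$-increasing sequence
$\langle h_i:i<\cf\delta\rangle$ of ordinal functions such that each $h_i$
is $<^*$-below a member of $\overline f\rest\delta$ and each member of
$\overline f\rest\delta$ is $<^*$-below some $h_i$. We quote the following
from pcf theory.

\begin{fact}\label{pcf}
Let $\mu$ be singular of countable cofinality.
\begin{enumerate}
\item There is a scale at $\mu$ \cite[Ch.~II, Theorem 1.5]{Sh}.
\item There is a scale at $\mu$ in which all points of uncountable
cofinality are flat, provided that the weak square principle
$\square^*_\mu$ holds \cite{CFM}, or that $\bd_\mu>\mu^+$
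(\cite[Ch.~II, Claim 1.3]{Sh}; see \cite[\S2.2]{KKS}).
\end{enumerate}
\end{fact}

The next lemma is standard.

\begin{lemma}\label{eub}
\begin{enumerate}
\item If $h$ is an exact upper bound of $\overline f\rest\delta$ and
$f_\xi<^*v$ for all $\xi<\delta$, then $h\le^*v$.
\item If all points of uncountable cofinality are flat in some scale at
$\mu$, then there is a good scale at $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $a=\{k:v(k)<h(k)\}$ is infinite. Let $u$ agree with $v$ on $a$
and vanish elsewhere. Then $u<^*h$, so $u<^*f_\xi<^*v$ for some
$\xi<\delta$. This is impossible on $a$.

(2) Let $\langle h_i:i<\cf\delta\rangle$ witness that $\delta$ is flat, and
let $h$ be its pointwise supremum. All values of $h$ have cofinality
$\cf\delta>\omega$. Hence every $u<^*h$ is $<^*$-below some $h_i$, and $h$
is an exact upper bound of $\overline f\rest\delta$. By (1),
$h\le^*f_\delta$, so after a finite change $h\in\prod_k\mu_k$. Replace
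$f_\delta$ by $h$, simultaneously for all $\delta$ of uncountable
cofinality. The new sequence is $<^*$-increasing and has the same successor
terms as $\overline f$. So it is a good scale.
\end{proof}

\section{A discretely Lindel\"of space}

From now on a scale $\overline f$ in $\prod_k\mu_k$ is fixed. It is not
assumed to be smooth in this section.

\begin{theorem}\label{main}
For every singular $\mu$ of countable cofinality there is a
zero-dimensional discretely Lindel\"of space of Lindel\"of number $\mu$ and
weight at most $\mu^+$.
\end{theorem}

The proof has two steps. After defining the space and its levels, we show
that a discrete set cannot escape all levels. Then we show that the levels
are Lindel\"of.

\subsection{The topology}
Let $K=\prod_{k<\omega}(\mu_k+1)$ and let $\pi$ be the product of the order
topologies. Thus $(K,\pi)$ is compact and zero-dimensional. For $\xi<\lam$
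and $k,n<\omega$ put
\[
H_{\xi,k}=\{g\in K: g(k)\le f_\xi(k)\},\qquad
C_{\xi,n}=K\setminus\bigcup_{k\ge n}H_{\xi,k}.
\]
Each $H_{\xi,k}$ is $\pi$-clopen, so each \emph{cone} $C_{\xi,n}$ is
$\pi$-closed. Let $\tau$ be the topology generated by $\pi$ together with
all cones. Topological terms refer to $\tau$, unless $\pi$ is mentioned.

The cones are clopen, so $K$ is a zero-dimensional Hausdorff space of
weight at most $\lam$. Every neighbourhood of a point $g$ contains a set
\begin{equation}\label{basic}
W\cap C_{\xi_1,n_1}\cap\dots\cap C_{\xi_p,n_p}\ni g,
\end{equation}
where $p\ge0$ and $W$ is a $\pi$-clopen set which depends on finitely many
coordinates.

The \emph{levels} are the closed sets
\[
L_\xi=K\setminus\bigcup_{n}C_{\xi,n}
=\{g\in K: g(k)\le f_\xi(k)\text{ for infinitely many }k\}.
\]
They increase with $\xi$. Since $\overline f$ is cofinal, their union is
\[
X=\{g\in K: g(k)<\mu_k\text{ for infinitely many }k\}.
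\]
This is the space of Theorem~\ref{main}.

Call $A\subseteq K$ \emph{bounded} if it is contained in a level. A union
of at most $\mu$ bounded sets is bounded; in particular, so is every subset
of $X$ of size at most $\mu$. A set $A$ is unbounded if and only if for
every $u\in\prod_k\mu_k$ there is $g\in A$ with $u<^*g$.

\subsection{Unbounded sets}

\begin{lemma}\label{unbounded}
Suppose that $A\subseteq K$ is unbounded and that $N_g$ is a neighbourhood
of $g$ for each $g\in A$. Then $N_g\cap A$ is unbounded for some $g\in A$.
\end{lemma}

\begin{proof}
By \eqref{basic}, for each $g\in A$ there are $n_g<\omega$ and
$u_g\in\prod_k\mu_k$ such that, for all $m\ge n_g$ and $h\in K$,
\begin{equation}\label{tail}
h\rest m=g\rest m\ \text{ and }\ h(k)>u_g(k)\text{ for all }k\ge m
\quad\Longrightarrow\quad h\in N_g.
\end{equation}
Indeed, let $W$ depend only on coordinates below $n_g$, and let $u_g$
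dominate $f_{\xi_1},\dots,f_{\xi_p}$ everywhere. Fix $n>0$ for which
$B=\{g\in A:n_g\le n\}$ is unbounded.

\begin{claim}\label{stem}
There are $m\ge n$ and $t\in\prod_{k<m}(\mu_k+1)$ such that for every
$u\in\prod_k\mu_k$ some $h\in B$ extends $t$ and satisfies $h(k)>u(k)$ for
all $k\ge m$.
\end{claim}

\begin{proof}
Otherwise choose a counterexample $u_t$ for each $t$ of length at least
$n$. For $k\ge n$ let $u(k)$ be the supremum of the ordinals $u_t(k)$, over
all $t$ of length between $n$ and $k$. There are only $\mu_{k-1}$ such $t$,
so $u(k)<\mu_k$. As $B$ is unbounded, there are $h\in B$ and $m\ge n$ with
$h(k)>u(k)$ for all $k\ge m$. This contradicts the choice of
$u_{h\rest m}$.
\end{proof}

Take $m$ and $t$ from the Claim, and any $g\in B$ which extends $t$. Given
$u\in\prod_k\mu_k$, apply the Claim to $\max\{u,u_g\}$. The resulting
$h\in B$ satisfies $u<^*h$, and it lies in $N_g$ by \eqref{tail}. So
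$N_g\cap A$ is unbounded.
\end{proof}

The following consequence will be applied twice.

\begin{lemma}\label{criterion}
Let $T\subseteq X$, and suppose that $T\cap L_\xi$ is Lindel\"of for every
$\xi<\lam$.
\begin{enumerate}
\item $T$ is discretely Lindel\"of and linearly Lindel\"of.
\item Suppose also that $T$ is unbounded, and that
$\langle\mu_k:k<n\rangle\cat g\rest[n,\omega)\in T$ for all $g\in T$ and
$n<\omega$. Then the Lindel\"of number of $T$ is $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $D\subseteq T$ be discrete. Each $g\in D$ has a neighbourhood $N_g$
with $N_g\cap D=\{g\}$, and $\{g\}$ is bounded. By Lemma~\ref{unbounded},
$D\subseteq L_\xi$ for some $\xi$. The closure of $D$ in $T$ is then a
closed subspace of $T\cap L_\xi$, so it is Lindel\"of.

Next let $A\subseteq T$ have uncountable regular cardinality $\theta$. If
$|A\cap L_\xi|=\theta$ for some $\xi$, then $A$ has a complete accumulation
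point in the Lindel\"of space $T\cap L_\xi$. Otherwise $\theta=\lam$ and
$A$ is unbounded. If no point of $A$ were a complete accumulation point of
$A$, each $g\in A$ would have a neighbourhood $N_g$ with
$|N_g\cap A|\le\mu$, contrary to Lemma~\ref{unbounded}.

(2) The open sets $U_{k,\gamma}=\{g:g(k)\le\gamma\}$, for $k<\omega$ and
$\gamma<\mu_k$, cover $X$. Consider fewer than $\mu$ of them. There are
$n<\omega$ and $u\in\prod_k\mu_k$ such that $\gamma\le u(k)$ whenever
$U_{k,\gamma}$ is among them and $k\ge n$. Choose $g\in T$ and $m\ge n$
with $g(k)>u(k)$ for all $k\ge m$. The point
$\langle\mu_k:k<m\rangle\cat g\rest[m,\omega)$ of $T$ is not covered. So
the Lindel\"of number is at least $\mu$.

Suppose that a cover $\V$ of $T$ by open subsets of $K$ has no subcover of
size at most $\mu$. Each $T\cap L_\xi$ is covered by countably many members
of $\V$. So we can choose $g_\xi\in T$ and $V_\xi\in\V$, by recursion on
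$\xi<\lam$, with
$g_\xi\in V_\xi\setminus(L_\xi\cup\bigcup_{\eta<\xi}V_\eta)$. The set
$\{g_\xi:\xi<\lam\}$ is unbounded and meets each $V_\xi$ in at most $\mu$
points. This again contradicts Lemma~\ref{unbounded}.
\end{proof}

\subsection{The levels are Lindel\"of}
We shall prove that the whole of $K$ is Lindel\"of. The reason is that on
each $\pi$-closed set the two topologies agree at some point.

\begin{lemma}\label{point}
Every nonempty $\pi$-closed $F\subseteq K$ contains a point $g$ with the
following property: whenever $g\in C_{\xi,n}$, there is a $\pi$-clopen
$W\ni g$ with $W\cap F\subseteq C_{\xi,n}$.
\end{lemma}

\begin{proof}
By a \emph{piece} we mean a nonempty set $W\cap F$ with $W$ $\pi$-clopen.
It is enough to find $g\in F$ such that
\begin{itemize}
\item[$(*)$] for each $\xi$ with $g\notin L_\xi$, some piece containing $g$
is a subset of $C_{\xi,m}$ for some $m$.
\end{itemize}
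For if $g\in C_{\xi,n}$, we may then remove from this piece the finitely
many sets $H_{\xi,k}$ with $n\le k<m$, none of which contains $g$.

For a piece $A$, let $r(A)$ be the first $\xi<\lam$ such that $A$ meets
$H_{\xi,k}$ for infinitely many $k$, and let $r(A)=\lam$ if there is no
such $\xi$. Observe that $A'\subseteq A$ implies $r(A')\ge r(A)$, and that
\begin{equation}\label{rank}
\xi<r(A)\quad\Longrightarrow\quad A\subseteq C_{\xi,m}\text{ for some }m.
\end{equation}
If $r(A)=\lam$ for some piece $A$, then every $g\in A$ satisfies $(*)$. So
assume that $r(A)<\lam$ for all pieces.

Let $\A$ be a countable family of pieces which contains $F$, and contains
$A\cap H_{r(A),k}$ whenever $A\in\A$, $k<\omega$ and this intersection is
nonempty. For $A\in\A$ put
\[
s(A)=\sup\{r(A'):A'\in\A,\ A'\subseteq A\}<\lam .
\]
Let $\delta$ be the least value of $s$, and choose $A_0\in\A$ with
$s(A_0)=\delta$. Then $s(A)=\delta$ for all $A\in\A$ with $A\subseteq A_0$.
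If one of these $A$ has $r(A)=\delta$, we take that one as our $A_0$. Let
$\langle\zeta_j:j<\omega\rangle$ enumerate
$\{r(A):A\in\A,\ A\subseteq A_0\}$, possibly with repetitions. Thus
$\sup_j\zeta_j=\delta$.

We define $A_0\supseteq A_1\supseteq\cdots$ in $\A$. Given $A_j$, first
find $B_j\in\A$ with
\[
B_j\subseteq A_j,\qquad \zeta_j\le r(B_j)\le\delta .
\]
If $\zeta_j<\delta$ this is possible because $s(A_j)=\delta$. If
$\zeta_j=\delta$, then $r(A_0)=\delta$ by the choice of $A_0$, and
$B_j=A_j$ will do. Now $B_j$ meets $H_{r(B_j),k}$ for infinitely many $k$,
and $f_{r(B_j)}\le^*f_\delta$. So there is $k_j\ge j$ such that
\[
A_{j+1}:=B_j\cap H_{r(B_j),k_j}\neq\emptyset
\quad\text{and}\quad f_{r(B_j)}(k_j)\le f_\delta(k_j).
\]

By $\pi$-compactness there is $g\in\bigcap_jA_j$. We have
$g(k_j)\le f_\delta(k_j)$ for all $j$, so $g\in L_\delta$. Hence, if
$g\notin L_\xi$, then $\xi<\delta$, and $\xi<\zeta_j\le r(A_{j+1})$ for
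some $j$. By \eqref{rank}, the piece $A_{j+1}$ witnesses $(*)$ for $\xi$.
\end{proof}

\begin{lemma}\label{lindelof}
$K$ is Lindel\"of.
\end{lemma}

\begin{proof}
Let $\V$ be an open cover of $K$. Call a set \emph{small} if countably many
members of $\V$ cover it. Let $G$ be the union of all small $\pi$-clopen
sets. By $\pi$-compactness, every $\pi$-clopen subset of $G$ is small. So
it suffices to show that $F=K\setminus G$ is empty.

If it is not, take $g\in F$ from Lemma~\ref{point}. Some $V\in\V$ contains
a neighbourhood of $g$ of the form \eqref{basic}. Shrinking $W$ to a
smaller $\pi$-clopen neighbourhood of $g$, we may assume that
$W\cap F\subseteq C_{\xi_l,n_l}$ for $l=1,\dots,p$. Then
\[
W\subseteq V\cup\bigcup_{l=1}^{p}\ \bigcup_{k\ge n_l}(W\cap H_{\xi_l,k}).
\]
Each of the countably many sets $W\cap H_{\xi_l,k}$ on the right is
$\pi$-clopen and disjoint from $F$, hence small. Therefore $W$ is small,
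and $g\in G$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A scale exists by Fact~\ref{pcf}(1). Each $L_\xi$ is closed in $K$, so it
is Lindel\"of by Lemma~\ref{lindelof}. The space $X$ contains
$\prod_k\mu_k$ and is invariant under finite changes. Hence both parts of
Lemma~\ref{criterion} apply to $T=X$.
\end{proof}

Taking $\mu=\aleph_\omega$, we get the answer to Arhangel'ski\u\i's
question.

\begin{corollary}
There is a Tychonoff space which is not Lindel\"of, although the closure of
each of its discrete subspaces is Lindel\"of.
\end{corollary}

\section{A normal example from a good scale}

\begin{theorem}\label{normal}
If there is a good scale at $\mu$, then there is a normal zero-dimensional
space of cardinality $\mu^+$ and Lindel\"of number $\mu$ which is
discretely Lindel\"of and linearly Lindel\"of.
\end{theorem}

Assume in this section that $\overline f$ is good. Put
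$f_\lam(k)=\mu_k$ for all $k$. Then $f_\lam$ is an exact upper bound of
$\overline f$, and its values have uncountable cofinality. Let
$S=\{\delta\le\lam:\cf\delta>\omega\}$, and for $\delta\in S$ let
\[
E_\delta=\{g\in K: g=^*f_\delta\text{ and }\cf g(k)>\omega
\text{ for all }k\}.
\]
By goodness, $E_\delta$ is nonempty. For $\gamma\le\lam$ put
$Y_\gamma=\bigcup\{E_\delta:\delta\in S,\ \delta\le\gamma\}$. The space of
Theorem~\ref{normal} is
\[
Y=Y_\lam\setminus E_\lam\subseteq X,
\]
with the topology $\tau$. Note that $Y\cap L_\xi=Y_\xi$ for $\xi<\lam$.

We first show that all $Y_\gamma$ are Lindel\"of, including $Y_\lam$. Then
we show that disjoint closed subsets of $Y$ have disjoint closures in
$Y_\lam$. Both steps use the following observation, which is immediate from
\eqref{basic}:
\begin{equation}\label{box}
\text{every neighbourhood of $g\in Y_\lam$ contains $(u,g]$ for some
$u<g$.}
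\end{equation}

\subsection{The Lindel\"of property}
Let $Q_n$ be the set of those $t\in\prod_{k<n}(\mu_k+1)$ all of whose
values have uncountable cofinality, with the product topology.

\begin{lemma}\label{finite}
$Q_n$ is Lindel\"of.
\end{lemma}

\begin{proof}
We show that $Q(t)=\{s\in Q_n:s\le t\}$ is Lindel\"of, by induction on
$t\in\prod_{k<n}(\mu_k+1)$ in the pointwise order, which is well founded.
If $t\notin Q_n$, then some $t(k)$ is zero, a successor, or of countable
cofinality. So $Q(t)$ is the union of a countable family of earlier sets
$Q(t')$. If $t\in Q_n$, then the part of $Q(t)$ outside a given
neighbourhood of $t$ is contained in the union of $n$ earlier sets.
\end{proof}

\begin{lemma}\label{levels}
$Y_\gamma$ is Lindel\"of for every $\gamma\le\lam$.
\end{lemma}

\begin{proof}
We use induction on $\gamma$. If $\gamma\notin S$, then $Y_\gamma$ is the
union of a countable family of earlier sets $Y_\xi$. So let $\gamma\in S$,
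and let $\V$ be a cover of $Y_\gamma$ by open subsets of $K$. For each
$g\in E_\gamma$ use \eqref{box} to choose $u_g<g$ such that $(u_g,g]$ is
contained in a member of $\V$. Fix $n_0$ with $\cf f_\gamma(k)>\omega$ for
all $k\ge n_0$.

Let $n\ge n_0$. For $t\in Q_n$, the point
$g=t\cat f_\gamma\rest[n,\omega)$ lies in $E_\gamma$, and
$\prod_{k<n}(u_g(k),g(k)]$ is an open neighbourhood of $t$. By
Lemma~\ref{finite}, there is a countable set $G_n$ of such points $g$ whose
neighbourhoods cover $Q_n$. For $k\ge n$ put
\[
w_n(k)=\sup\{u_g(k):g\in G_n\}<f_\gamma(k).
\]
Then every $h\in Y_\lam$ which satisfies $w_n(k)<h(k)\le f_\gamma(k)$ for
all $k\ge n$ lies in $(u_g,g]$ for some $g\in G_n$.

Let $w(k)=\max\{w_n(k):n_0\le n\le k\}$ for $k\ge n_0$. Then
$w<^*f_\gamma$, so by exactness $w<^*f_\xi$ for some $\xi<\gamma$. Every
$h\in Y_\gamma\setminus Y_\xi$ satisfies $w<^*h\le^*f_\gamma$, and
therefore lies in $(u_g,g]$ for some $g\in\bigcup_nG_n$. Thus countably
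many members of $\V$ cover $Y_\gamma\setminus Y_\xi$. By the induction
hypothesis, countably many more cover $Y_\xi$.
\end{proof}

\subsection{Normality}

\begin{lemma}\label{closures}
Disjoint closed subsets of $Y$ have disjoint closures in $Y_\lam$.
\end{lemma}

\begin{proof}
Let $A$ and $B$ be closed in $Y$, and suppose that $z\in E_\lam$ lies in
the closures of both. We shall find a point of $A\cap B$.

For every $u<z$, the set $(u,z]$ is a neighbourhood of $z$. Indeed,
$u\in\prod_k\mu_k$, so there are $\xi$ and $m$ such that
$u(k)<f_\xi(k)$ and $z(k)=\mu_k$ for all $k\ge m$. Then
\[
z\in C_{\xi,m}\cap\{h:u(k)<h(k)\le z(k)\text{ for all }k<m\}
\subseteq(u,z].
\]
So every such set $(u,z]$ meets both $A$ and $B$.

Let $A^n=\{g\in A:g(k)<\mu_k\text{ for all }k\ge n\}$, and define $B^n$ in
the same way. These sets increase with $n$, and their unions are $A$ and
$B$. The pointwise supremum of countably many functions below $z$ is again
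below $z$. It follows that for all sufficiently large $n$,
\begin{equation}\label{meets}
(u,z]\text{ meets both $A^n$ and $B^n$, for every }u<z.
\end{equation}
Fix such an $n>0$ with $z(k)=\mu_k$ for all $k\ge n$. Let
$P=\prod_{k<n}z(k)$. For $k\ge n$ we have $|P|\cdot\aleph_1\le
\mu_{n-1}<\mu_k$.

By recursion on $i<\omega_1$ choose $\xi_i<\lam$,
$v_i\in\prod_{k\ge n}\mu_k$ and, for each $s\in P$, points $a_{i,s}\in A^n$
and $b_{i,s}\in B^n$, so that:
\begin{enumerate}
\item[(i)] $\xi_j<\xi_i$ and $v_j<^*f_{\xi_i}$ for all $j<i$;
\item[(ii)] for $k\ge n$, the ordinal $v_i(k)$ is greater than
$f_{\xi_i}(k)$ and greater than $v_j(k)$, $a_{j,s}(k)$ and $b_{j,s}(k)$ for
all $j<i$ and $s\in P$;
\item[(iii)] $a_{i,s},b_{i,s}\in(s\cat v_i,z]$.
\end{enumerate}
Clause (ii) can be met because $\mu_k$ is regular and larger than $|P|$,
and clause (iii) because of \eqref{meets}.

Put $\delta=\sup_i\xi_i$ and $v(k)=\sup_iv_i(k)$ for $k\ge n$. Then
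$\delta<\lam$ and $v(k)<\mu_k$, and all these ordinals have cofinality
$\omega_1$. Let $g=(z\rest n)\cat v$.

\begin{claim}
$g\in Y$.
\end{claim}

\begin{proof}
All values of $g$ have uncountable cofinality, so it is enough to see that
$g=^*f_\delta$. By (ii), $f_\xi<^*g$ for all $\xi<\delta$. Smoothness and
Lemma~\ref{eub}(1) give $f_\delta\le^*g$. By (i), $v_i<^*f_\delta$ for all
$i$. So there is $m\ge n$ such that uncountably many $i$ satisfy
$v_i(k)<f_\delta(k)$ for all $k\ge m$. Hence $g\le^*f_\delta$.
\end{proof}

Now let $u<g$. Then $s=u\rest n$ belongs to $P$, and there is a single
$i<\omega_1$ with $u(k)<v_i(k)$ for all $k\ge n$. By (iii), and by (ii) at
stage $i+1$, both $a_{i,s}$ and $b_{i,s}$ lie in $(u,g]$. In view of
\eqref{box}, $g$ is in the closures of $A$ and of $B$. So $g\in A\cap B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{normal}]
By Lemma~\ref{levels}, $Y_\lam$ is regular and Lindel\"of, hence normal. By
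Lemma~\ref{closures}, $Y$ is normal as well. Each $Y\cap L_\xi=Y_\xi$ is
Lindel\"of. The set $Y$ is unbounded, and it is closed under replacing the
first $n$ values of a point by $\mu_0,\dots,\mu_{n-1}$. So both parts of
Lemma~\ref{criterion} apply to $T=Y$. Finally, each $E_\delta$ has
cardinality $\mu$, so $|Y|=\mu^+$.
\end{proof}

Together with Fact~\ref{pcf}(2) and Lemma~\ref{eub}(2), this gives:

\begin{corollary}
Suppose that $\square^*_\mu$ holds or $\bd_\mu>\mu^+$, for some singular
$\mu$ of countable cofinality. Then there is a normal linearly Lindel\"of
space which is not Lindel\"of. In particular, if $V=L$ there is such a
space of cardinality $\aleph_{\omega+1}$.
\end{corollary}

J.~Steel \cite{St} proved that the failure of $\square_\mu$ at a singular
strong limit cardinal $\mu$ implies the axiom of determinacy in
$L(\mathbb R)$. Since $\square_\mu$ implies $\square^*_\mu$, we can apply
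this to $\mu=\beth_\omega$.

\begin{corollary}
If every normal linearly Lindel\"of space is Lindel\"of, then the axiom of
determinacy holds in $L(\mathbb R)$.
\end{corollary}

Good scales can be destroyed with the help of large cardinals. In
Theorem~\ref{main}, Lemma~\ref{point} makes up for their absence. But the
points which it provides need not belong to $Y$, and our proof of normality
does not extend to them. So we leave open:

\begin{problem}
Does ZFC alone prove that there is a normal linearly Lindel\"of space which
is not Lindel\"of?
\end{problem}

\end{document}
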